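\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\H{\mathcal{H}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\per{\mathsf{p}}
\def\dist{\textup{dist}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}

\title[Phase separation for the 2D area-preserving flow]{Complete Phase Separation for the Area-Preserving Mean Curvature Flow in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that coarsening never stops for the planar area-preserving mean curvature flow started from a disordered set. For Poisson unions of disks with any area fraction, and for a more general class of stationary random sets, every infinite-volume limit of flat flows is a function of the initial set, and its perimeter per unit area tends to zero as time goes to infinity. No noise is added, the data need not be dilute, and arbitrary changes of topology are allowed.
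\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behaviour of the area-preserving mean curvature flow in the situation it was designed to describe: a disordered mixture of two phases filling a very large planar region.

Recall that a family of smooth sets $E(t)$ solves this flow if its normal velocity is
\begin{equation}\label{eq:flow}
V=-\kappa+\lambda(t)\qquad\text{on }\pa E(t),
\end{equation}
where $\kappa$ is the curvature and the multiplier $\lambda(t)$ keeps the area constant. It is the standard model of interface-controlled coarsening \cite{W,MuSe}. The physical prediction is that, at every area fraction, the domains grow without bound and the perimeter per unit area decays like $t^{-1/2}$; see for instance \cite{CMPS}. Along the way components vanish, collide and pinch off, so a weak notion of solution is needed. We use \emph{flat flows}, the limits of the minimizing movements scheme of \cite{ATW,LS}, adapted to \eqref{eq:flow} by Mugnai, Seis and Spadaro \cite{MSS}.

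For a bounded initial set the asymptotics is known. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} proved that every planar flat flow converges exponentially to a union of equal disks. For results in three dimensions and for eventual regularity see \cite{JN,JMOS,AJJ}. These theorems do not say whether coarsening takes place. Their constants depend on the initial set, and they allow a pattern of very many droplets to freeze into almost as many equal disks.

The known estimates which are uniform in the size of the system limit how \emph{fast} a pattern can coarsen. They go back to Kohn and Otto \cite{KO}, and were obtained for \eqref{eq:flow}, for collections of convex particles, in \cite{Dai,MuSe}. No universal estimate can hold in the other direction, because arrays of equal disks and arrays of parallel stripes are equilibria, and they can have any perimeter density. One has to show that disordered data avoid both. Lower bounds on coarsening are available for mean-field models of droplet sizes \cite{Con}, and the early stage of the Allen--Cahn equation with random data is described in \cite{HLR}.

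We show here that the full flow \eqref{eq:flow}, started from disordered data of any area fraction, is trapped neither by disks nor by stripes, and that the two phases separate completely.

\subsection{Statement of the main results}

We write $D_r(x)$ for open disks, $D_r=D_r(0)$, $Q_L=[-L/2,L/2)^2$ and $\T_L=\R^2/(L\Z)^2$. The perimeter of $E$ is $P(E)$, and $d_E=\dist(\cdot,E)-\dist(\cdot,E^c)$ is its signed distance.

As in \cite{JMPS}, the starting point is a quantitative form of the Alexandrov theorem. The constants in \cite{JMPS} depend on the area and on the perimeter of the set. In the inequality we need they are absolute.

\begin{theorem}\label{thm:alex}
There is an absolute constant $C$ such that, for every $L>0$, every open set $E\subset\T_L$ of class $C^2$ and every $\lambda\ne0$,
\[
P(E)\le C\Big(|\lambda|\min\{|E|,|\T_L\setminus E|\}+\lambda^{-2}\|\kappa-\lambda\|_{L^2(\pa E)}^2\Big).
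\]
\end{theorem}

We now describe the initial data. Let $E_0\subset\R^2$ be a random open set. We identify it with $d_{E_0}\in C(\R^2)$, with the topology of locally uniform convergence, and denote its law by $\PP$. We call $E_0$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(H1)] $\PP$ is stationary, ergodic and invariant under the rotation by $\pi/2$. Almost surely $E_0$ is the interior of its closure and $|\pa E_0|=0$. Moreover $\EE P(E_0;Q_1)<\infty$.
\item[(H2)] Almost surely $E_0$ and its complement both contain arbitrarily large disks.
\item[(H3)] For every $A>0$ and all large $R$ there are random sets $F_R$, coupled with $E_0$, whose laws have densities with respect to $\PP$ that are bounded in $L^2(\PP)$ uniformly in $R$, and such that
\[
\dist\big(\overline{E_0}\cap\overline{D_R},\,\R^2\setminus F_R\big)>A/R
\]
with probability tending to one as $R\to\infty$.
\end{itemize}
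The area fraction $\phi=\PP(0\in E_0)$ then lies in $(0,1)$. The basic example is the Boolean model, a union of disks with Poisson centres and independent radii. For a suitably regular law of the radii it is admissible at every intensity, so that $\phi$ is arbitrary; see Lemma~\ref{lem:boolean}. Some disorder beyond (H1) is necessary, as a randomly shifted square lattice of disjoint equal disks shows.

Fix a realization of $E_0$ and let $E_0^L\subset\T_L$ be the periodization of $E_0\cap Q_L$. Let $L_n\to\infty$, let $E^n(t)$ be \emph{any} flat flow in $\T_{L_n}$ starting from $E_0^{L_n}$, and let $z_n$ be uniformly distributed in $Q_{L_n}$. Suppose that for all $t_1,\dots,t_k\ge0$ the joint law of
\[
d_{E_0^{L_n}}(z_n+\cdot)\in C(\R^2),\qquad \chi_{E^n(t_i)}(z_n+\cdot)\in L^1_{\rm loc}(\R^2),\quad i=1,\dots,k,
\]
converges. We call the limit $(E_0,\{E(t)\}_{t\ge0})$ a \emph{thermodynamic limit}. It describes the flow as seen from a typical point of a large torus. Its perimeter per unit area is $\per(t)=\EE P(E(t);Q_1)$.

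\begin{theorem}\label{thm:main}
Let $E_0$ be admissible. For almost every realization, every sequence of flat flows as above has a subsequence with a thermodynamic limit. In every such limit the initial set has law $\PP$, and the following hold.
\begin{itemize}
\item[(i)] For every $t$, the set $E(t)$ is almost surely a measurable function of $E_0$, which commutes with translations and with the rotation by $\pi/2$. It has area fraction $\phi$, and $\per(t)>0$.
\item[(ii)] The phases separate completely:
\[
\lim_{t\to\infty}\per(t)=0 .
\]
\end{itemize}
\end{theorem}

In finite volume this means that domains of any given size appear within a time that does not depend on the size of the system.

\begin{corollary}\label{cor:time}
For almost every realization of an admissible set and all $\e,R>0$ there is $T$ with the following property. For every $L\ge T$ and every flat flow in $\T_L$ starting from $E_0^L$ there is $t\le T$ such that
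\[
\frac1{|D_R|}\int_{D_R}\big|E(t)\Delta(E(t)+y)\big|\,dy\le\e L^2 .
\]
\end{corollary}

Part (i) is an essential step towards part (ii). Flat flows are not known to be unique, and the multiplier couples all parts of the torus. A solution could therefore conceivably break the rotational symmetry and organize itself into stripes in finite time. We exclude this by a localized avoidance principle: two flows with the same multiplier, which are ordered with a margin of order $t/R$ in a disk of radius $2R$, remain ordered in the disk of radius $R$ up to time $t$. In two dimensions, enlarging the data by a margin of order $1/R$ in such a disk changes their law only by a density bounded in $L^2$. This balance is the one used by Aizenman and Wehr \cite{AW} for random field models in equilibrium. The avoidance principle is related to the approximate finite speed of propagation of Armstrong and Cardaliaguet \cite{AC}.

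Let us also say what is not proved. The argument gives no rate, so the predicted law $t^{-1/2}$ is not established. We do not claim that the thermodynamic limit is independent of the subsequence. The quantity $\per(t)$ is the perimeter of the limit set, so it does not count layers whose thickness vanishes as $L_n\to\infty$. Finally, the method uses both the dimension and the avoidance principle, and does not cover higher dimensions or the Mullins--Sekerka flow.

\subsection{Structure of the paper}
Section~\ref{sec:2} contains the geometric estimate, Proposition~\ref{prop:alex}, from which Theorem~\ref{thm:alex} follows. In Section~\ref{sec:3} we recall the minimizing movements scheme and prove deterministic estimates which are uniform in $L$. Proposition~\ref{prop:persist} shows that a pattern of droplets keeps the sign of its multiplier until it has dissipated a fixed fraction of its energy, and Lemma~\ref{lem:avoid} is the avoidance principle. In Section~\ref{sec:4} we pass to the thermodynamic limit and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:time}.

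\section{A quantitative Alexandrov theorem with absolute constants}\label{sec:2}

In this section and the next, $c$ and $C$ are positive absolute constants. Subsets of $\T_L$ are identified with periodic subsets of $\R^2$ when convenient.

Let $E\subset\T_L$ be of class $C^2$, with outer normal $\nu$ and curvature $\kappa$, positive on convex sets. For $x\in\pa E$ let $\gamma_x:\R\to\R^2$ be the positively oriented arclength parametrization of the boundary with $\gamma_x(0)=x$. For each $s$ the map $x\mapsto\gamma_x(s)$ preserves $\H^1$ on $\pa E\subset\T_L$. Hence, for every function $g$ and every $\ell>0$,
\begin{equation}\label{eq:fubini}
\int_{\pa E}\Big(\int_{-\ell}^{\ell}|g(\gamma_x(s))|\,ds\Big)^2d\H^1(x)\le4\ell^2\int_{\pa E}g^2\,d\H^1 .
\end{equation}
We also use the following \emph{non-crossing property}: two arcs of the boundaries of $C^2$ sets $E_n$ cannot converge in $C^1$ to arcs which cross transversally at an interior point. Otherwise, for large $n$, $\pa E_n$ would have two different tangent lines at some point.

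The next proposition says that if the curvature is close to $\lambda\neq0$, then a fixed fraction of the perimeter is visible at the scale $1/|\lambda|$.

\begin{proposition}\label{prop:alex}
There is an absolute constant $\eta\in(0,200^{-2}]$ with the following property. Let $E\subset\T_L$ be an open set of class $C^2$, let $\lambda\ne0$, and assume
\begin{equation}\label{eq:small}
\int_{\pa E}(\kappa-\lambda)^2\,d\H^1\le\eta\lambda^2P(E).
\end{equation}
Then there is a smooth vector field $\xi$ on $\T_L$ such that
\[
|\xi|\le1,\qquad|\nabla\xi|\le C|\lambda|,\qquad|\nabla^2\xi|\le C\lambda^2,\qquad\int_{\pa E}\xi\cdot\nu\,d\H^1\ge\frac{P(E)}{40}.
\]
\end{proposition}

\begin{proof}
After rescaling, and passing to the complement if needed, we may assume $\lambda=1$. Write $P=P(E)$. Given $\sigma>0$, call $x\in\pa E$ \emph{good} if $\int_{-1}^1|\kappa(\gamma_x(s))-1|\,ds\le\sigma$, and \emph{bad} otherwise. For good $x$, the arc $\gamma_x|_{[-1,1]}$ is $C\sigma$-close in $C^1$ to an arc of the unit circle centred at $x-\nu(x)$. Let $S$ be the set of good points $x$ for which there is a good point $y$ with
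\[
|x-y|\le\sigma\qquad\text{and}\qquad|\nu(x)+\nu(y)|<\tfrac12 .
\]

\medskip
\noindent\textbf{Step 1.} We claim that, for a sufficiently small absolute constant $\sigma$:
\begin{itemize}
\item[(a)] if $x,y$ are good and $|x-y|\le\sigma$, then $|\nu(x)-\nu(y)|<\frac12$ or $|\nu(x)+\nu(y)|<\frac12$;
\item[(b)] the points $x$ and $x'=\gamma_x(1/2)$ never both belong to $S$.
\end{itemize}
We argue by contradiction, letting $\sigma\to0$. The arcs through two good points at distance at most $\sigma$ converge to arcs of unit circles through a common point. By the non-crossing property they are tangent there, which proves (a).

If (b) fails, we may assume that in the limit $x$ and $x'$ lie on the unit circle centred at the origin, at angular distance $1/2$. The arcs through the corresponding points $y$ and $y'$ are tangent to this circle at $x$ and $x'$, with the opposite normal. They therefore lie on the unit circles centred at $2x$ and $2x'$. These two circles meet transversally at a point whose distance from both $x$ and $x'$ is less than $0.3$. This contradicts the non-crossing property.

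We fix such a $\sigma$. By (b), $\H^1(S)\le P/2$. By \eqref{eq:fubini} and \eqref{eq:small}, the bad points have length at most $4\sigma^{-2}\eta P$. We choose $\eta$ so that this is at most $P/100$.

\medskip
\noindent\textbf{Step 2.} We claim that for some $e\in\{\pm e_1,\pm e_2\}$
\begin{equation}\label{eq:shift}
\|\chi_E(\cdot+\sigma e)-\chi_E\|_{L^1(\T_L)}\ge\sigma P/20 .
\end{equation}
The good points outside $S$ have length at least $0.49P$. Hence for one of the four vectors $e$ the set $G$ of such points with $\nu\cdot e\le-1/\sqrt2$ satisfies $\mu(G)\ge0.08P$, where $\mu=|\nu\cdot e|\,\H^1$ on $\pa E$.

Almost every line parallel to $e$ crosses $\pa E$ transversally, entering and leaving $E$ alternately. By the area formula, $\mu$ is the integral over these lines of the counting measure of the crossings. So the maps which send a crossing to the next one, or to the previous one, are injective and preserve $\mu$.

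Let $x\in G$ and let $y$ be the next or the previous crossing. Then $\nu(y)\cdot e>0$, so $|\nu(x)-\nu(y)|>\frac12$. If $|x-y|\le\sigma$, then $y$ must be bad, since otherwise (a) would give $x\in S$. Thus, after removing from $G$ a set of $\mu$-measure at most $0.02P$, each remaining point $x$ has no other crossing within distance $\sigma$. For such $x$ and $0<s<\sigma$, the point $z=x-se$ satisfies $z\notin E$ and $z+\sigma e\in E$. The segments obtained from different points $x$ are disjoint, and \eqref{eq:shift} follows.

\medskip
\noindent\textbf{Step 3.} Conclusion. Let $\varrho$ be an even mollifier supported in $D_{\sigma/80}$ and set $u=\varrho*\chi_E$. Since $\|u-\chi_E\|_{L^1}\le\sigma P/80$, estimate \eqref{eq:shift} gives
\[
\sigma\|\nabla u\|_{L^1}\ge\|u(\cdot+\sigma e)-u\|_{L^1}\ge\sigma P/40 .
\]
Define $\xi=-\varrho*(\nabla u/|\nabla u|)$, where the quotient is zero on $\{\nabla u=0\}$. Then $|\xi|\le1$, the first two derivatives of $\xi$ are bounded by an absolute constant, and $\int_{\pa E}\xi\cdot\nu\,d\H^1=\|\nabla u\|_{L^1}\geq P/40$.
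\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:alex}}]
If \eqref{eq:small} fails, the inequality holds with $C=1/\eta$. Otherwise it follows from Proposition~\ref{prop:alex}, because $\int_{\pa E}\xi\cdot\nu\,d\H^1=\int_E\div\xi\,dx=-\int_{\T_L\setminus E}\div\xi\,dx$.
\end{proof}

\section{The area-preserving flat flow in a large torus}\label{sec:3}

Let $L\ge1$ and let $E_0\subset\T_L$ be a set of finite perimeter with $m=|E_0|\in(0,L^2)$. We take the time step $h$ smaller than an absolute constant and such that $\sqrt h\,P(E_0)<\min\{m,L^2-m\}$. Following \cite{MSS,JMPS}, a \emph{discrete flow} is a sequence $(E_k)$ in which $E_k$ minimizes
\begin{equation}\label{eq:min}
F\mapsto P(F)+\frac1h\int_Fd_{k-1}\,dx+\frac1{\sqrt h}\big||F|-m\big|,\qquad d_{k-1}=d_{E_{k-1}} .
\end{equation}
A \emph{flat flow} is an $L^1$ limit of $E_{\lfloor t/h\rfloor}$ along a sequence $h\to0$. By the H\"older estimate of \cite{MSS}, we may take the convergence to be locally uniform in $t$. Passing to complements maps discrete flows to discrete flows. We use the following quantities, all but the last of which are normalized by the area of the torus:
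\[
p_k=\frac{P(E_k)}{L^2},\qquad q_k=\frac{\big||E_k|-m\big|}{L^2\sqrt h},\qquad e_k=p_k+q_k,\qquad\D_k=\int_{E_k\Delta E_{k-1}}|d_{k-1}|\,dx .
\]

We recall the basic properties of the scheme from \cite[Section 3]{MSS}. They are stated there in $\R^n$. Apart from the energy comparison, their proofs are local at the scale $\sqrt h$, so they hold in $\T_L$ with absolute constants. For $k\ge1$ the set $E_k$ is open and of class $C^2$, and
\begin{gather}
\D_k\le hL^2(e_{k-1}-e_k),\label{eq:energy}\\
d_{k-1}\le C\sqrt h\ \text{ on }\overline{E_k},\qquad d_{k-1}\ge-C\sqrt h\ \text{ outside }E_k,\label{eq:linfty}\\
d_{k-1}=h(\lambda_k-\kappa)\ \text{ on }\pa E_k,\label{eq:EL}\\
w_k:=L^{-2}\int_{\pa E_k}(\kappa-\lambda_k)^2\,d\H^1\le\frac{C\D_k}{h^2L^2}\le\frac Ch(e_{k-1}-e_k).\label{eq:w}
\end{gather}
The multiplier satisfies $|\lambda_k|\le h^{-1/2}$, with equality if $q_k>0$.

Moreover, for $k\ge1$ the set $E_k$ satisfies the interior and exterior ball conditions with radius $2r_h$, where $r_h=c\sqrt h$. Indeed, by \eqref{eq:linfty} and \eqref{eq:EL}, the rescaled set $h^{-1/2}E_k$ is a $(C,1)$-minimizer of the perimeter with $|\kappa|\le C$. Planar minimizing cones are half-planes. By compactness and the $\e$-regularity theorem \cite[Part III]{Maggi}, the rescaled boundary is therefore a single graph in each disk of a small absolute radius centred on it.

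Our first lemma shows that neither the set nor the distribution of its normals can change without dissipation. The proof uses the tilt functional of the relative entropy method; compare \cite{FHLS}.

\begin{lemma}\label{lem:transport}
Let $1\le j<k$, and set $\tau=(k-j)h$, $\Delta=e_j-e_k$ and $K=L^{-2}\sum_{i=j}^{k-1}h\int_{\pa E_i}\kappa^2\,d\H^1$. Then
\begin{equation}\label{eq:L1}
L^{-2}|E_k\Delta E_j|\le C\sqrt{\tau e_j\Delta}.
\end{equation}
If in addition $q_j=0$, then for every smooth field $B$ of symmetric matrices on $\T_L$
\begin{equation}\label{eq:varifold}
L^{-2}\Big|\int_{\pa E_k}B\nu\cdot\nu\,d\H^1-\int_{\pa E_j}B\nu\cdot\nu\,d\H^1\Big|
\le C\|B\|_\infty\big(\Delta+\sqrt{K\Delta}\big)+C\|\nabla B\|_\infty\sqrt{\tau e_j\Delta}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $j<i\le k$ and write $E=E_i$, $F=E_{i-1}$, $d=d_F$. In the tube $U=\{|d|<r_h\}$ let $N=\nabla d$ and let $\pi$ be the projection onto $\pa F$. Then $|\nabla N|\le2|\kappa_F\circ\pi|$, and the normal coordinates have Jacobian between $\frac12$ and $\frac32$. For $y\in\pa F$ let $\ell(y)$ be the length of $(E\Delta F)\cap U\cap\pi^{-1}(y)$. Integrating $|d|$ along normal segments gives $\int_{\pa F}\ell^2\,d\H^1\le C\D_i$. Also $|(E\Delta F)\setminus U|\le\D_i/r_h$. Hence
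\[
|E\Delta F|\le C\sqrt{P(F)\D_i}+C\D_i/\sqrt h .
\]
Summing over $i$, and using \eqref{eq:energy} and $\sqrt h\,\Delta\le\sqrt{\tau e_j\Delta}$, we obtain the bound in \eqref{eq:L1} for $L^{-2}\sum_i|E_i\Delta E_{i-1}|$.

Next let $\zeta=(1-d^2/r_h^2)_+$, so that $|\nabla\zeta|\le C|d|/h$. Then
\[
I_i:=\int_{E\Delta F}\big(|\nabla\zeta|+\zeta|\nabla N|\big)\,dx\le\frac{C\D_i}h+C\|\kappa_F\|_{L^2(\pa F)}\sqrt{\D_i},
\]
and so $\sum_iI_i\le CL^2(\Delta+\sqrt{K\Delta})$. Since $\zeta N=\nu_F$ on $\pa F$, the divergence theorem gives
\[
0\le T_i:=\int_{\pa E}(1-\zeta N\cdot\nu)\,d\H^1\le P(E)-P(F)+CI_i .
\]
If $q_j=0$, then $p_k\le e_k\le e_j=p_j$, and therefore $\sum_iT_i\le C\sum_iI_i$.

Finally let $Z=\zeta\,\big(2BN-(BN\cdot N)N\big)$. On $\pa F$ we have $Z\cdot\nu=B\nu\cdot\nu$. For unit vectors $\nu$ and $N$,
\[
B\nu\cdot\nu-\big(2BN-(BN\cdot N)N\big)\cdot\nu=B(\nu-N)\cdot(\nu-N)-(BN\cdot N)(1-N\cdot\nu).
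\]
It follows that $|B\nu\cdot\nu-Z\cdot\nu|\le3\|B\|_\infty(1-\zeta N\cdot\nu)$ on $\pa E$. Applying the divergence theorem to $Z$ we get
\[
\Big|\int_{\pa E}B\nu\cdot\nu\,d\H^1-\int_{\pa F}B\nu\cdot\nu\,d\H^1\Big|\le C\|B\|_\infty(T_i+I_i)+C\|\nabla B\|_\infty|E\Delta F| .
\]
Summing over $i$ proves \eqref{eq:varifold}.
\end{proof}

The second lemma controls the steps at which the area constraint is violated.

\begin{lemma}\label{lem:pen}
If $k\ge1$ and $q_k>0$, then $p_k\le Chw_k$. Moreover, there is an absolute constant $\delta_0\in(0,\frac12)$ such that, if $1\le j\le J$, $q_j=0$ and $e_J\ge(1-\delta_0)e_j$, then $q_k=0$ for all $j\le k\le J$.
\end{lemma}

\begin{proof}
Rescale by $h^{-1/2}$, which turns \eqref{eq:min} into the same functional with $h=1$. If $q_k>0$, we may assume $\lambda_k=1$, by passing to the complement. Suppose that $\int_{\pa E_k}(\kappa-1)^2\le\e P(E_k)$, and write $o(1)$ for quantities which vanish with $\e$. There is $x\in\pa E_k$ with $\int_{-10}^{10}(\kappa\circ\gamma_x-1)^2\,ds\le20\e$. So $\gamma_x|_{[-10,10]}$ is $C^1$-close to a parametrized unit circle, and by the ball condition it closes up after one turn. It bounds a region $D$ close to a unit disk, and $E_k$ lies on its inner side.

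By \eqref{eq:EL}, the $1$-Lipschitz function $d_{k-1}$ is small in $L^2(\pa D)$, hence uniformly small on $\pa D$. Thus $-d_{k-1}\le\dist(\cdot,\pa D)+o(1)$ in $D$. Replacing $E_k$ by $E_k\setminus D$ then changes the three terms of \eqref{eq:min} by a total of at most
\[
-2\pi+\frac\pi3+\pi+o(1).
\]
This contradicts minimality for small $\e$, and proves the first assertion.

For the second, suppose $j<k\le J$, $q_{k-1}=0$ and $q_k>0$. By the first assertion and \eqref{eq:w}, $p_k\le C\delta_0e_j$. By \eqref{eq:L1}, $q_k\le h^{-1/2}L^{-2}|E_k\Delta E_{k-1}|\le C\sqrt{\delta_0}\,e_j$. For small $\delta_0$ this contradicts $e_k\ge(1-\delta_0)e_j$.
\end{proof}

With $\eta$ as in Proposition~\ref{prop:alex}, we call $k\geq1$ a \emph{droplet step} if $\lambda_k\ne0$ and $w_k\le\eta\lambda_k^2p_k$. At all other steps
\begin{equation}\label{eq:nondroplet}
\lambda_k^2p_k\le Cw_k\qquad\text{and}\qquad L^{-2}\int_{\pa E_k}\kappa^2\,d\H^1\le Cw_k .
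\end{equation}
The following estimate holds on time intervals of arbitrary length.

\begin{proposition}\label{prop:persist}
Let $\delta_0$ be a sufficiently small absolute constant. Let $1\le j\le J$ with $q_j=0$ and $e_J\ge(1-\delta_0)e_j$, and assume that $j$ is a droplet step. Then
\[
\operatorname{sign}(\lambda_j)\,\lambda_k\ge c\,e_J-C\sqrt{w_k/e_J}\qquad\text{for all }j\le k\le J .
\]
\end{proposition}

\begin{proof}
We may assume $\lambda_j>0$. Set $r=1/\lambda_j$ and $a=e_j=p_j$. By Lemma~\ref{lem:pen}, $q_k=0$ and $a/2\le p_k\le a$ for $j\le k\le J$. Let $\xi$ be the field given by Proposition~\ref{prop:alex} for $E_j$ and $\lambda_j$, and define
\[
X_k=L^{-2}\int_{\pa E_k}\xi\cdot\nu\,d\H^1,\qquad Y_k=L^{-2}\int_{\pa E_k}\div_\tau\xi\,d\H^1=L^{-2}\int_{\pa E_k}\kappa\,\xi\cdot\nu\,d\H^1 .
\]
Then $X_k\le a$, $|Y_k|\le Ca/r$ and
\begin{equation}\label{eq:XY}
|Y_k-\lambda_kX_k|\le\sqrt{aw_k}.
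\end{equation}
Since $a/40\le X_j\le\|\div\xi\|_\infty\le C/r$, we have $1/r\ge ca$. From \eqref{eq:XY} and $\sqrt\eta\le1/200$ we also get $Y_j\ge a/(50r)$.

Let $N=\lfloor r^2/h\rfloor$. As $r^2\ge h$, we have $N\ge1$ and $r^2/2\le Nh\le r^2$. Consider the steps $j\le k\le\min\{j+N,J\}$. By \eqref{eq:L1}, $|X_k-X_j|\le C\sqrt{\delta_0}\,a$, so $X_k\ge a/80$ if $\delta_0$ is small. Then \eqref{eq:XY} gives
\[
|\lambda_k|\le C/r+C\sqrt{w_k/a}.
\]
Together with \eqref{eq:w} and $hw_j\le a$, this shows that $K\le Ca$ in Lemma~\ref{lem:transport}. We apply \eqref{eq:varifold} with $B=(\div\xi)I-\frac12(\nabla\xi+\nabla\xi^T)$, for which $B\nu\cdot\nu=\div_\tau\xi$. We obtain $|Y_k-Y_j|\le C\sqrt{\delta_0}\,a/r$, and so $Y_k\ge a/(60r)$ if $\delta_0$ is small. Using \eqref{eq:XY} once more,
\begin{equation}\label{eq:lower}
\lambda_k\ge\frac1{60r}-80\sqrt{w_k/a}.
\end{equation}
Since $1/r\ge ca$ and $a\ge e_J$, this is the claim for these steps.

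If $j+N<J$, then by \eqref{eq:w} there is $k\in(j,j+N]$ with $w_k\le C\delta_0a/r^2$. For small $\delta_0$, \eqref{eq:lower} gives $\lambda_k\ge1/(70r)$, and hence $w_k\le\eta\lambda_k^2p_k$. So $k$ is a droplet step with positive multiplier, $q_k=0$ and $e_J\ge(1-\delta_0)e_k$. We repeat the argument with $k$ in place of $j$, and reach $J$ after finitely many repetitions.
\end{proof}

From now on $\delta_0$ is fixed. We turn to the avoidance principle. There is no comparison principle for \eqref{eq:flow} in general. However, two translated or rotated copies of one discrete flow have the same multipliers, and they can be compared. The proof is a doubling of variables, with a penalization modelled on the grim reaper.

\begin{lemma}\label{lem:avoid}
There is an absolute constant $C_1$ with the following property. Let $0<\rho\le1$, $t,V>0$ and $R\ge C_1(1+V+t/\rho)$, and let $h$ be sufficiently small depending only on $\rho$ and $R$. Let $(E_k)$ and $(F_k)$ be the images of one periodic discrete flow under two rigid motions of $\R^2$. Assume that $Jh\le t$, that $\sum_{k=1}^Jh|\lambda_k|\le V$, and that
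\[
\dist\big(\overline{E_0}\cap\overline{D_{2R}},\,\R^2\setminus F_0\big)\ge3\rho .
\]
Then $E_J\cap D_R\subset F_J$.
\end{lemma}

\begin{proof}
The closed sets $G_k=\R^2\setminus F_k$ satisfy \eqref{eq:linfty} and \eqref{eq:EL} with the multipliers $-\lambda_k$. Fix a smooth convex function $\psi$ on $[0,3)$ which vanishes on $[0,1]$ and equals $-\log(3-s)$ plus a constant near $s=3$. Set $\Psi(s)=\rho\psi(s/\rho)$ for $s<3\rho$ and $\Psi(s)=\infty$ otherwise. Then
\begin{equation}\label{eq:Psi}
0\le\Psi''\le\frac C\rho\big(1+(\Psi')^2\big).
\end{equation}
Let $\beta(x)=\sqrt{1+|x|^2}$ and
\[
\Phi(x,y)=\Psi(|x-y|)+\beta(x),\qquad M_k=\inf\big\{\Phi(x,y):x\in\overline{E_k},\ y\in G_k\big\}.
\]
By assumption $M_0\ge2R$. We claim that
\begin{equation}\label{eq:M}
M_k\le2R\quad\Longrightarrow\quad M_{k-1}\le M_k+Ch\big(|\lambda_k|+1/\rho\big).
\end{equation}
Given this, $M_J\ge2R-C(V+t/\rho)>R+1$ if $C_1$ is large. A point of $E_J\cap G_J\cap D_R$ would give $M_J\le R+1$, so the lemma follows.

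To prove \eqref{eq:M}, let $(x,y)$ attain $M_k\le2R$. The function $\Phi$ is smooth on a fixed neighbourhood of the compact set $\{\Phi\le2R\}$, and there $|\nabla^2\Phi|\le\Gamma$ for some $\Gamma=\Gamma(\rho,R)$. Let $v=\nabla_x\Phi$ and $v'=\nabla_y\Phi$ at $(x,y)$. Then $|v'|=\Psi'(|x-y|)$ and $|v+v'|\le1$.

If $v\ne0$, then $x\in\pa E_k$ and $v=-|v|\nu(x)$. Differentiating $\Phi$ twice along $\pa E_k$, with unit tangent $\tau$ and curvature $\kappa_x$ at $x$, we get
\begin{equation}\label{eq:second}
|v|\kappa_x\ge-\nabla^2_x\Phi(\tau,\tau).
\end{equation}
The same holds for $y$, $G_k$ and $v'$.

If $d_{E_{k-1}}(x)\le s$, there is $\bar x\in\overline{E_{k-1}}$ with $|\bar x-x|\le|s|$ and $v\cdot(\bar x-x)\le|v|s$. Indeed, for $s\ge0$ take a nearest point. For $s<0$ take $\bar x=x+sv/|v|$, or $\bar x=x$ if $v=0$. We argue in the same way for $y$. Hence, if $d_{E_{k-1}}(x)\le s$, $d_{G_{k-1}}(y)\le s'$ and $|s|,|s'|\le C\sqrt h$, Taylor's formula gives
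\begin{equation}\label{eq:taylor}
M_{k-1}\le M_k+|v|s+|v'|s'+H\big(s^2+s'^2\big),
\end{equation}
where $H$ is any bound for $|\nabla^2\Phi|$ within distance $C\sqrt h$ of $(x,y)$. We distinguish two cases.

\medskip
\textbf{Case 1:} $|v'|\le3$. For small $h$ we have $\Psi'\le4$ near $(x,y)$. By \eqref{eq:Psi}, and since $\Psi$ vanishes on $[0,\rho]$, we may take $H=C/\rho$. If $v\ne0$ let $s=h(\lambda_k-\kappa_x)=d_{E_{k-1}}(x)$. If $v=0$ let $s=\max\{d_{E_{k-1}}(x),0\}$. In both cases $|s|\le C\sqrt h$ by \eqref{eq:linfty}, and $|v|s\le h(4|\lambda_k|+C/\rho)$ by \eqref{eq:second}. We choose $s'$ in the same way, and \eqref{eq:taylor} gives \eqref{eq:M}.

\medskip
\textbf{Case 2:} $|v'|>3$. Now $|v|>2$, so $x$ and $y$ are both boundary points, and \eqref{eq:second} gives $\kappa_x,\kappa_y\ge-\Gamma$. Since $|v+v'|\le1$, the unit tangents at $x$ and $y$ can be oriented so that $|\tau-\tau'|\le C/|v'|$. We move both points along the boundaries with unit speed. The Hessian of $\Psi(|\cdot|)$ at $x-y$ is at most $C|v'|^2/\rho$, and $|\nabla^2\beta|\le1$. The second derivative test therefore gives
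\[
|v|\kappa_x+|v'|\kappa_y\ge-\frac{C|v'|^2}{\rho}|\tau-\tau'|^2-1\ge-\frac C\rho .
\]
The same lower bound holds for the truncations $\tilde\kappa_x=\min\{\kappa_x,2\Gamma\}$ and $\tilde\kappa_y=\min\{\kappa_y,2\Gamma\}$. Indeed, if one of them equals $2\Gamma$ the sum is nonnegative, because $\frac23\le|v|/|v'|\le\frac43$.

We take $s=h(\lambda_k-\tilde\kappa_x)$, $s'=h(-\lambda_k-\tilde\kappa_y)$ and $H=\Gamma$, which is allowed by \eqref{eq:EL}. Then $|v|s+|v'|s'\le h|\lambda_k|+Ch/\rho$. Moreover, since $|\lambda_k|\le h^{-1/2}$,
\[
\Gamma(s^2+s'^2)\le C\Gamma\big(h^{3/2}|\lambda_k|+h^2\Gamma^2\big)\le h(|\lambda_k|+1)
\]
for small $h$. Again \eqref{eq:taylor} gives \eqref{eq:M}.
\end{proof}

\section{The asymptotics in the thermodynamic limit}\label{sec:4}

We first check the hypotheses for our main example. Let $(x_i,r_i)$ be a Poisson process in $\R^2\times(0,\infty)$ with intensity $\gamma\,dx\,f(r)\,dr$, where $\gamma>0$ and $f$ is a positive probability density on $(0,\infty)$, extended by zero. The \emph{Boolean model} $E_0$ is the interior of $\bigcup_i\overline{D_{r_i}(x_i)}$.

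\begin{lemma}\label{lem:boolean}
Assume that $\int_0^\infty r^2f(r)\,dr<\infty$ and that, for small $\delta>0$,
\[
\int_0^\infty\frac{(f(r-\delta)-f(r))^2}{f(r)}\,dr\le C_f\,\delta^2 .
\]
Then the Boolean model is admissible for every $\gamma>0$.
\end{lemma}

For instance $f(r)=r^2e^{-r}/2$ is allowed, since in this case $|f(r-\delta)/f(r)-1|\le C\delta(1+1/r)$. The area fraction $\phi=1-\exp(-\pi\gamma\int r^2f)$ takes every value in $(0,1)$ as $\gamma$ varies.

\begin{proof}
The family of disks is locally finite, and the model is isotropic and ergodic \cite{MR}. Its mean perimeter per unit area is at most $2\pi\gamma\int rf$. Any given disk is covered with positive probability and vacant with positive probability. This gives (H1) and, by ergodicity, (H2).

To obtain $F_R$, increase by $\delta=2A/R$ the radii of all disks centred in $D_{2R}$. The result is again a Poisson process. Its density with respect to the original one has second moment
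\[
\exp\Big(\gamma|D_{2R}|\int_0^\infty\frac{(f(r-\delta)-f(r))^2}{f(r)}\,dr\Big)\le\exp\big(16\pi\gamma C_fA^2\big).
\]
The expected number of disks centred outside $D_{2R}$ which meet $\overline{D_R}$ is at most $4\pi\gamma\int_R^\infty r^2f$, and this tends to zero. If there is no such disk, the distance in (H3) is at least $\delta$.
\end{proof}

Let now $E_0$ be admissible. By the ergodic theorem, almost every realization has the following two properties: $P(E_0;Q_L)\le CL^2$ for large $L$, and the law of $d_{E_0}(z+\cdot)$, with $z$ uniform in $Q_L$, converges to $\PP$. We fix such a realization. Both properties pass to the periodizations. Indeed, cutting adds at most $4L$ to the perimeter, and it does not change $d_{E_0}$ on $D_M(z)$ when $\dist(z,\pa Q_L)>2M+|d_{E_0}(z)|$.

Let $E^n(t)$ be flat flows in $\T_{L_n}$, with $L_n\to\infty$. We choose discrete flows $(E^n_k)$ with time steps $h_n\le L_n^{-3}$ such that
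\[
\big|E^n(t)\Delta E^n_{\lfloor t/h_n\rfloor}\big|\le1\qquad\text{for }t\le n .
\]
The flat flows and these discrete flows have the same thermodynamic limits, so we work with the latter. We usually omit the index $n$. Let $\bar e=\sup_ne_0<\infty$. By Helly's theorem we may assume that
\[
e_{\lfloor t/h\rfloor}\to\A(t)\qquad\text{for all }t\ge0,
\]
where $\A$ is nonincreasing. We record four consequences of the construction.

First, $|E_k|/L^2\to\phi$ uniformly in $k$, because $q_k\le\bar e$.

Second, the isoperimetric inequality in the torus gives $p_k\ge c(\phi)/L$. By Lemma~\ref{lem:pen} and \eqref{eq:w}, there are at most $C(\phi)\bar eL$ steps with $q_k>0$. Hence
\begin{equation}\label{eq:pensteps}
\sum_{k:\,q_k>0}h\,(1+|\lambda_k|)\le C(\phi)\bar eL\sqrt h\to0 .
\end{equation}

Third, by (H2), for all $K_0,\e>0$ there is $R_0$ such that, for large $n$,
\begin{equation}\label{eq:seeds}
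\big|\{z\in\T_L:\ D_{R_0}(z)\text{ contains the centre of a disk of radius }K_0\text{ lying in }E_0^L\}\big|\ge(1-\e)L^2 .
\end{equation}
The same holds for the complement of $E_0^L$.

Fourth, $|E_1\Delta E_0^L|=o(L^2)$, by \eqref{eq:linfty} and $\PP(0\in\pa E_0)=0$. Together with \eqref{eq:L1} this gives
\begin{equation}\label{eq:holder}
\limsup_{n\to\infty}L^{-2}\big|E_{\lfloor t/h\rfloor}\Delta E_{\lfloor s/h\rfloor}\big|\le C\bar e\sqrt{|t-s|}\qquad\text{for all }s,t\ge0 .
\end{equation}

The bound $p_k\le\bar e$ makes the laws of the translated sets tight in $L^1_{\rm loc}$. By a diagonal argument over rational times and by \eqref{eq:holder}, a subsequence has a thermodynamic limit. We fix any such limit. It is stationary, its initial set has law $\PP$, and every $E(t)$ has area fraction $\phi$. The map $t\mapsto\chi_{E(t)}$ is continuous in mean, and $\per(t)\le\A(t)$ by lower semicontinuity.

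The next lemma shows that the multiplier cannot keep one sign for long, because the rare large disks in \eqref{eq:seeds} would grow and cover the torus.

\begin{lemma}\label{lem:seeds}
Given $T,V,b,G>0$, there is $\Theta$ such that the following holds for large $n$. Let $1\le j\le J$ with $jh\le T$ and $\sum_{k<j}h|\lambda_k|\le V$. Assume that for one choice of the sign
\[
\pm\lambda_k\ge b-g_k\quad\text{for }j\le k\le J,\qquad\text{where }g_k\ge0\text{ and }\sum_{k=j}^Jhg_k^2\le G .
\]
Then $\sum_{k=j}^Jh(1+|\lambda_k|)\le\Theta$.
\end{lemma}

\begin{proof}
By symmetry we consider the positive sign. Let $\rho_*=\max\{1,4/b\}$ and
\[
K_0=\rho_*+1+V+T+6G/b .
\]
Let $z$ be the centre of a disk of radius $K_0$ in $E_0^L$, and set $\rho_k=\dist(z,E_k^c)$. If $\rho_{k-1}\ge\rho_*+1$, then $\rho_k\ge\rho_*$ by \eqref{eq:linfty}. At a point $x\in\pa E_k$ nearest to $z$ we have $\kappa(x)\le1/\rho_k$ and $d_{k-1}(x)\le\rho_k-\rho_{k-1}$. So \eqref{eq:EL} gives
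\[
\rho_k\ge\rho_{k-1}+h\lambda_k-h\min\{1,b/4\}.
\]
For $j\le k\le J$, considering separately the cases $g_k\le b/2$ and $g_k>b/2$, we find
\[
\lambda_k-\frac b4\ge\frac{|\lambda_k|}4+\frac b8-\frac6b\,g_k^2 .
\]
By the choice of $K_0$ and by induction, $\rho_k\ge\rho_*+1$ for all $k\le J$, and
\[
\rho_J\ge\sum_{k=j}^Jh\Big(\frac{|\lambda_k|}4+\frac b8\Big).
\]
Take $R_0$ from \eqref{eq:seeds} with $\e=(1-\phi)/2$. If the last sum exceeded $R_0$, we would have $|E_J|\ge\frac{1+\phi}2L^2$. This is impossible for large $n$.
\end{proof}

\begin{lemma}\label{lem:TV}
If $\A(T)>0$, then $\limsup_{n\to\infty}\sum_{kh\le T}h|\lambda_k|<\infty$.
\end{lemma}

\begin{proof}
Let $\alpha=\A(T)/2$, so that $e_k\ge\alpha$ for $kh\le T$ and large $n$. Divide the steps $1\le k\le T/h$ into consecutive blocks, starting a new block whenever $e_k$ falls below $(1-\delta_0)$ times its value at the start of the current block. The number of blocks is bounded in terms of $\bar e/\alpha$.

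Each block splits into three consecutive parts, which may be empty. The first part consists of the initial steps with $q_k>0$, and is negligible by \eqref{eq:pensteps}. In the rest of the block $q_k=0$, by Lemma~\ref{lem:pen}. The second part consists of the following steps which precede the first droplet step among them. There \eqref{eq:nondroplet} and \eqref{eq:w} give $\sum h\lambda_k^2\le C\bar e/\alpha$.

On the third part, Proposition~\ref{prop:persist} gives the hypothesis of Lemma~\ref{lem:seeds} with $b=c\alpha$, $g_k=C\sqrt{w_k/\alpha}$ and $G=C\bar e/\alpha$. So the sum of $h|\lambda_k|$ over this part is bounded in terms of the sum over all the earlier steps. The claim follows by induction on the blocks.
\end{proof}

We can now show that the limit has no randomness other than that of the initial set.

\begin{proposition}\label{prop:factor}
If $t>0$ and $\A(t)>0$, then $E(t)$ is almost surely a measurable function of $E_0$, which commutes with translations and with the rotation by $\pi/2$.
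\end{proposition}

\begin{proof}
Let $\pi$ be the law of $(d_{E_0},\chi_{E(t)})$, let $\pi'$ be its image under the rotation by $\pi/2$, and set $\tilde\pi=\frac12(\pi+\pi')$. The measure $\tilde\pi$ is stationary and its first marginal is $\PP$. Every point of its support is a limit of translated, and possibly rotated, copies of $(d_{E_0^{L_n}},\chi_{E^n_{\lfloor t/h_n\rfloor}})$, along the whole sequence.

Let $V$ be a bound given by Lemma~\ref{lem:TV}. For large $R$ set $\rho=2C_1t/R$, so that $\rho\le1$ and $R\ge C_1(1+V+t/\rho)$. Let $(d,\chi)$ and $(d',\chi')$ be points of the support of $\tilde\pi$ such that
\begin{equation}\label{eq:margin}
\dist\big(\{d\le0\}\cap\overline{D_{2R}},\,\{d'\ge0\}\big)>3\rho .
\end{equation}
This condition is stable under locally uniform convergence, so it holds for the approximating copies. These are copies of the same discrete flow, and $h_n\to0$. Lemma~\ref{lem:avoid} therefore gives
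\begin{equation}\label{eq:order}
\chi\le\chi'\qquad\text{a.e.\ in }D_R .
\end{equation}

Let $u(d)\in L^\infty(\R^2;[0,1])$ be the conditional expectation of $\chi$ given $d$ under $\tilde\pi$. Let $u^+(d)$ and $u^-(d)$ be the characteristic functions of $\{u(d)>0\}$ and $\{u(d)=1\}$. These maps commute with translations. Since $\PP$ is ergodic, the averages of $u^\pm(d)$ over $D_R$ converge in $\PP$-probability to the constants $\phi^\pm=\EE\int_{Q_1}u^\pm(d)\,dx$.

By (H3) with $A=12C_1t$, we can couple $d$, of law $\PP$, with $d'=d_{F_{2R}}$ so that \eqref{eq:margin} holds with probability tending to one. Almost surely the conditional laws of $\tilde\pi$ at $d$ and at $d'$ are carried by the support of $\tilde\pi$. On the event \eqref{eq:margin} we may therefore average \eqref{eq:order} over both conditional laws. This gives $u(d)(1-u(d'))=0$, that is,
\[
u^+(d)\le u^-(d')\qquad\text{a.e.\ in }D_R .
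\]
The laws of $d'$ have densities bounded in $L^2(\PP)$. By the Cauchy--Schwarz inequality, the average of $u^-(d')$ over $D_R$ also converges in probability to $\phi^-$. Letting $R\to\infty$ we conclude that $\phi^+\le\phi^-$.

Since $u^-\le u^+$, it follows that $u(d)$ takes only the values $0$ and $1$. Hence $\chi=u(d)$ almost surely under $\tilde\pi$, and so under both $\pi$ and $\pi'$. In particular $\pi=\pi'$, which means that $u$ commutes with the rotation.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The existence of thermodynamic limits was shown above.

We first prove (i). An ergodic random set with area fraction $\phi\in(0,1)$ is almost surely neither empty nor the whole plane. For such a set $E$ there is $y\in\R^2$ with
\begin{equation}\label{eq:nontrivial}
0<\EE\big|(E\Delta(E+y))\cap Q_1\big|\le|y|\,\EE P(E;Q_1).
\end{equation}
In particular $\A(0)>0$. Let $T_*=\sup\{t:\A(t)>0\}$, and suppose that it is finite. By Proposition~\ref{prop:factor} and continuity in time, $E(T_*)$ is a function of $E_0$ commuting with translations, so it is ergodic. The first inequality in \eqref{eq:nontrivial} then holds for $E(T_*)$ and, by continuity, for $E(t)$ with some $t>T_*$. This gives $\A(t)\ge\per(t)>0$, a contradiction. Thus $T_*=\infty$, and (i) follows from Proposition~\ref{prop:factor} and \eqref{eq:nontrivial}.

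To prove (ii), set $a=\lim_{t\to\infty}\A(t)$. If $a=0$ we are done, because $\per\le\A$. So we assume $a>0$ and fix $t_1>0$ with $(1-\delta_0)\A(t_1)<a$.

\medskip
\noindent\textbf{Step 1.} There are no droplets at late times. We claim that for every $T$, if $n$ is large, all steps with $t_1+1\le kh\le T$ have $q_k=0$ and are not droplet steps.

Let $T'>T$. For large $n$ we have $e_{\lfloor T'/h\rfloor}\ge(1-\delta_0)e_{\lfloor t_1/h\rfloor}$. By \eqref{eq:pensteps} there is a step with $q_k=0$ and $kh\in[t_1,t_1+1]$. By Lemma~\ref{lem:pen}, $q_k=0$ at all later steps up to time $T'$.

Suppose that $j$ is a droplet step with $t_1+1\le jh\le T$. By Proposition~\ref{prop:persist}, the hypothesis of Lemma~\ref{lem:seeds} holds up to $J=\lfloor T'/h\rfloor$. Here $b=ca$, $G=C\bar e/a$, and $V$ is the bound of Lemma~\ref{lem:TV} at time $T$. None of these depends on $T'$, and so neither does $\Theta$. The choice $T'=T+\Theta+2$ gives a contradiction for large $n$.

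\medskip
\noindent\textbf{Step 2.} At late times the boundary consists of nearly parallel lines. Fix $t>t_1+2$ and $\theta>0$, let $T>3t$, and set
\[
R=\sqrt T,\qquad\delta(t)=\A(t-1)-a,\qquad\e(T)=\A(T/3)-a .
\]
By Step 1, \eqref{eq:nondroplet} and \eqref{eq:w}, there is a step $J$ with $T/2\le Jh\le T$ and
\begin{equation}\label{eq:flat}
R^2L^{-2}\int_{\pa E_J}\kappa^2\,d\H^1\le C\e(T)+o(1),
\end{equation}
where $o(1)\to0$ as $n\to\infty$.

Call $x\in\pa E_J$ \emph{straight} if $\int_{-MR}^{MR}|\kappa(\gamma_x(s))|\,ds\le1/M$. We choose $M=M(\theta)$ so large that the tangent lines at any two straight points at distance at most $2R$ make an angle of at most $\theta$. This is possible by the non-crossing property, since after rescaling by $1/(MR)$ the two arcs converge, as $M\to\infty$, to segments with a common midpoint. By \eqref{eq:fubini} and \eqref{eq:flat}, the points which are not straight have length at most $CM^4(\e(T)+o(1))L^2$.

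For $z\in\T_L$ let $\tau(z)$ be the unit tangent at a straight point of $D_R(z)$, chosen measurably, and let $\tau(z)=e_1$ if there is no such point. Let $\varphi_R=R^{-2}\varphi(\cdot/R)$, where $\varphi$ is a standard mollifier supported in $D_1$, and define
\[
B=\varphi_R*(\tau\otimes\tau).
\]
Then $\|B\|_\infty\le1$, $\|\nabla B\|_\infty\le C/R$, and $B\nu\cdot\nu\le\theta^2$ at straight points. Therefore
\begin{equation}\label{eq:late}
L^{-2}\int_{\pa E_J}B\nu\cdot\nu\,d\H^1\le\bar e\theta^2+CM^4\e(T)+o(1).
\end{equation}

\medskip
\noindent\textbf{Step 3.} We carry this alignment back to time $t$. Let $j=\lfloor t/h\rfloor$. By Step 1, $q_j=0$, and by \eqref{eq:nondroplet} and \eqref{eq:w} both quantities $\Delta$ and $K$ of Lemma~\ref{lem:transport} are at most $C\delta(t)+o(1)$ between the steps $j$ and $J$. Since $R=\sqrt T$ and $\delta(t)\le\bar e$, estimates \eqref{eq:varifold} and \eqref{eq:late} give
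\begin{equation}\label{eq:early}
L^{-2}\int_{\pa E_j}B\nu\cdot\nu\,d\H^1\le\bar e\theta^2+CM^4\e(T)+C\sqrt{\bar e\,\delta(t)}+o(1).
\end{equation}

For a set $E\subset\R^2$ of locally finite perimeter define
\[
\mathcal G_R(E)=\min_{|v|=1}\int_{\R^2}\varphi_R\,d|\pa_v\chi_E| .
\]
This functional is lower semicontinuous in $L^1_{\rm loc}$. Choosing $v=\tau(z)$ and using the Cauchy--Schwarz inequality, we get
\[
\Big(L^{-2}\int_{\T_L}\mathcal G_R(E_j-z)\,dz\Big)^2\le\bar e\,L^{-2}\int_{\pa E_j}B\nu\cdot\nu\,d\H^1 .
\]
Letting $n\to\infty$ in \eqref{eq:early}, we obtain
\begin{equation}\label{eq:G}
\big(\EE\,\mathcal G_R(E(t))\big)^2\le\bar e\Big(\bar e\theta^2+CM^4\e(T)+C\sqrt{\bar e\,\delta(t)}\Big).
\end{equation}

\medskip
\noindent\textbf{Step 4.} Conclusion. By (i), the set $E(t)$ is ergodic and its law is invariant under the rotation by $\pi/2$. For each unit vector $v$, the mean ergodic theorem gives
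\[
\int_{\R^2}\varphi_R\,d|\pa_v\chi_{E(t)}|\to g(v):=\EE\,|\pa_v\chi_{E(t)}|(Q_1)\qquad\text{in mean, as }R\to\infty .
\]
The left-hand side is Lipschitz in $v$, with a constant whose expectation is $\per(t)$. Hence the convergence is uniform in $v$, and $\EE\,\mathcal G_R(E(t))\to\min_vg(v)$. By symmetry,
\[
2g(v)=g(v)+g(v^\perp)\ge\per(t).
\]
In \eqref{eq:G} we let $T\to\infty$, so that $R\to\infty$ and $\e(T)\to0$, and then we let $\theta\to0$. We conclude that
\[
\per(t)^2\le C\,\bar e^{\,3/2}\sqrt{\delta(t)} .
\]
Since $\delta(t)\to0$ as $t\to\infty$, this proves (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:time}}]
If the statement fails, there are $L_n\ge n$ and flat flows $E^n$ in $\T_{L_n}$ which violate the inequality for all $t\le n$. A subsequence has a thermodynamic limit, and for every $t$ this limit satisfies
\[
\e\le\frac1{|D_R|}\int_{D_R}\EE\big|(E(t)\Delta(E(t)+y))\cap Q_1\big|\,dy\le R\,\per(t).
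\]
This contradicts Theorem~\ref{thm:main}.
\end{proof}

\end{document}
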